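\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Citation}[theorem]{Citation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introexample}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Opp}{Opp}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\supp}{supp}

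\numberwithin{equation}{section}

\title{The $\Sigma$-invariants of Borel groups over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cB$ be a Borel subgroup of a Chevalley group scheme, let $\cU$ be its unipotent radical, and let $R$ be any commutative ring.
We determine the finiteness length and all $\Sigma$-invariants of every group between $\cU(R)$ and $\cB(R)$.
The answer is given in terms of the characters $v\circ\alpha$, where $v$ is a valuation of $R$ and $\alpha$ is a simple root.
A finitely generated group of this kind is of type $F_m$ if and only if no non-trivial sum of at most $m$ of these characters vanishes, and then these sums form the complement of $\Sigma^m$.
Schesler obtained this formula for $\cB(\Z[1/N])$ when the root system is classical and the prime factors of $N$ are large.
Our proof replaces Euclidean buildings by a localization technique for $\Sigma$-invariants.
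\end{abstract}

\maketitle

\section*{Introduction}

The \emph{finiteness length} $\phi(G)$ of a group $G$ is the supremum of all $m$ for which $G$ is of type $F_m$, that is, has a $K(G,1)$ with finitely many cells up to dimension $m$.
Groups of triangular matrices show how sensitive this number is to the ring of entries and to the shape of the diagonal.
Write $B_n(R)\leq\GL_n(R)$ for the upper triangular group over a commutative ring $R$, write $U_n(R)$ for the unitriangular group, and let
\[
A_n(R)=\{(a_{ij})\in B_n(R)\mid a_{11}=a_{nn}=1\}
\]
be Abels' group.
Over a ring $\mathcal{O}_S$ of $S$-integers, $\phi(B_n(\mathcal{O}_S))$ is infinite in characteristic zero by Tiemeyer~\cite{Tie}, and equals $|S|-1$ in positive characteristic by Bux~\cite{Bux}.
On the other hand, $\phi(A_n(\Z[1/p]))=n-2$, see Abels and Brown~\cite{AB}.
Schesler~\cite{Sch} extended the last result to the determinant one groups between $U_n(\Z[1/N])$ and $B_n(\Z[1/N])$, provided that the prime factors of $N$ are at least $2^{n-2}$.
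For general rings, Santos Rego~\cite{SR} proved $\phi(B_n(R))\leq\phi(B_2(R))$, and he and Strebel decided when $A_n(R)$ is finitely presented.

We treat all rings, all diagonals, and all degrees.
By a \emph{valuation} of $R$ we mean a map $v\colon R\to\R\cup\{\infty\}$ with $v(0)=\infty$, $v(1)=0$, $v(ab)=v(a)+v(b)$, and $v(a+b)\geq\min\{v(a),v(b)\}$.
Valuations are not normalized, so positive multiples of valuations are valuations.
Each $v$ gives homomorphisms
\[
\chi_{i,v}\colon B_n(R)\to\R,\quad (a_{jk})\mapsto v(a_{ii})-v(a_{i+1,i+1})\qquad(1\leq i<n).
\]

\begin{introtheorem}\label{intro:Fm}
Let $R$ be a commutative ring and let $U_n(R)\leq H\leq B_n(R)$ be finitely generated.
For every $m\geq1$ the following are equivalent.
\begin{enumerate}
\item $H$ is of type $F_m$.
\item $H$ is of type $FP_m$ over $\Q$.
\item There is no relation $\chi_{i_1,v_1}|_H+\dots+\chi_{i_k,v_k}|_H=0$ with $1\leq k\leq m$ and non-zero summands.
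\end{enumerate}
\end{introtheorem}

\begin{introexample}
For $H=B_n(R)$ a relation as in (3) splits into one relation for each $i$.
Hence $\phi(B_n(R))=\phi(B_2(R))$ for every $n\geq 2$ and every $R$.
\end{introexample}

\begin{introexample}
Let $H=A_n(R)$ with $n\geq3$, and suppose that the additive group of $R$ is not finitely generated.
By Theorem~\ref{thm:main}, $H$ is finitely generated exactly if $B_2(R)$ is, and then some valuation is non-zero on $R^\times$ by~\cite{BS80}.
In a sum of characters $\chi_{i,v}$, let $\psi_i\colon R^\times\to\R$ be the sum of the valuations that come with the index $i$.
The sum vanishes on $H$ exactly if $\psi_1=\dots=\psi_{n-1}$.
The shortest relations with $\psi_1\neq0$ have $n-1$ terms, and those with $\psi_1=0$ come from $B_2(R)$.
Thus $\phi(A_n(R))=\min\{n-2,\phi(B_2(R))\}$, as predicted in~\cite{SR}.
\end{introexample}

\subsection*{$\Sigma$-invariants}

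Theorem~\ref{intro:Fm} is derived from a computation of the invariants $\Sigma^m$ of Bieri, Neumann, Strebel, and Renz, which we regard as sets of non-zero characters.
Let $\cB=\cU\rtimes\cT$ be a Borel subgroup of a split reductive group scheme over $\Z$ and let $\Pi$ be its set of simple roots.
For $\cU(R)\leq H\leq\cB(R)$ we put
\[
\Delta(H)=\{v\circ\alpha|_H \mid \alpha\in\Pi,\ v\text{ a valuation of }R\}.
\]

\begin{introtheorem}\label{intro:Sigma}
Let $R$ be a commutative ring and let $\cU(R)\leq H\leq\cB(R)$ be of type $F_m$.
Then $\Sigma^m(H)=\Sigma^m(H;\Z)$, and a non-zero character of $H$ lies outside this set if and only if it is a sum of at most $m$ elements of $\Delta(H)$.
\end{introtheorem}

The closest earlier result is the main theorem of Schesler~\cite{Sch}, which concerns $H=\cB(\Z[1/N])$.
There the non-zero elements of $\Delta(H)$ are the positive multiples of the $v_p\circ\alpha$ with $p\mid N$.
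Schesler computed $\Sigma^\infty(H)$ and proved the ``if'' part.
He proved the ``only if'' part in type $A_{n+1}$ when all $p\mid N$ satisfy $p\geq2^n$, and in types $C_{n+1}$ and $D_{n+1}$ when they satisfy $p\geq2^{2n+1}$.
Witzel's conjecture, recorded in~\cite{Sch}, is that these restrictions are unnecessary.
It is the case $R=\Z[1/N]$ of Theorem~\ref{intro:Sigma}.
(Our signs agree with the final section of~\cite{Sch}.)
For $S$-integers in function fields, bounds for $\Sigma^m$ were given by Bux~\cite{Bux}.

The main point of Theorem~\ref{intro:Sigma} is that $R$ need not be arithmetic.
It may have any Krull dimension, and it may have zero divisors.

\begin{introexample}
Let $R$ be the coordinate ring of the complement of $n>d$ hyperplanes in general position in the projective $d$-space over a finite field.
Characters of $R^\times$ are vectors $\psi\in\R^n/\R(1,\dots,1)$.
Let $s(\psi)$ be the number of non-minimal coordinates of $\psi$.
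Valuations give exactly the $\psi$ with $s(\psi)\leq d$.
So $\cB(R)$ is of type $F_m$ if and only if $md<n$.
In that case a non-zero character $\sum_{\alpha\in\Pi}\psi_\alpha\circ\alpha$ lies in $\Sigma^m$ if and only if $\sum_\alpha\lceil s(\psi_\alpha)/d\rceil>m$.
\end{introexample}

In rank one $H$ is metabelian, and our theorems are instances of the $FP_m$-conjecture of Bieri and Groves~\cite{BG82} and of the related $\Sigma^m$-conjecture.
Published results on these include the case $m=2$ of the former~\cite{BS80}, its split case for $m=3$~\cite{BH}, groups of finite rank~\cite{Abe,Mei}, and the necessity of tameness for split extensions~\cite{Nos}.
They do not suffice for our purposes, and we prove what we need in Section~\ref{sec:tame}.
In higher rank the root system has to enter the argument, since Kochloukova~\cite{Koc} showed that the analogous formula fails for general nilpotent-by-abelian groups.

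\subsection*{Localization}

The arguments of~\cite{Bux,Sch} take place in a finite product of Euclidean buildings, with one factor for each relevant valuation.
For a general ring there is a continuum of such valuations.
We therefore let the character select finitely many of them.

Each $f\in R$ defines an endomorphism $[f]$ of $\cU(R)$, and passing to its mapping torus amounts to inverting $f$.
We attach to $[f]$ a number that behaves like a spectral radius.
If it is finite, a character outside $\Sigma^m$ extends to a character outside $\Sigma^m$ of the mapping torus.
The Chinese remainder theorem implies that this applies to one of any $m+1$ pairwise comaximal elements.
In the limit the ring becomes semilocal, and the character decomposes uniquely into valuations.
One more mapping torus separates these valuations from each other.
The resulting group acts on a join of opposition complexes, one for each valuation.
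Opposition complexes are also central in~\cite{Sch}, where they are taken over $\mathbb{F}_p$ and cause the restrictions on $p$ and on the type.
Ours approximate opposition complexes over local rings with infinite residue field, which are spherical in all types.

\subsection*{Outline}
Section~\ref{sec:background} lists the results that we quote.
Section~\ref{sec:tame} gives a first bound for $\Sigma^m$, which involves all positive roots instead of the simple ones.
Mapping tori and opposition complexes are studied in Sections~\ref{sec:tori} and~\ref{sec:opp}.
Section~\ref{sec:pos} contains the localization argument.
The converse is proved in Section~\ref{sec:neg}, and the main theorem in Section~\ref{sec:final}.

\section{Background on $\Sigma$-invariants and valuations}\label{sec:background}

Rings are commutative and unital, and $m\geq1$ is an integer.
A \emph{character} of a group $G$ is a homomorphism $\chi\colon G\to\R$, possibly zero.
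We write $G_\chi=\{g\mid\chi(g)\geq0\}$.
The Novikov ring $\widehat{\Z G}_\chi$ consists of the formal sums $\sum n_gg$ that have only finitely many terms below each value of $\chi$.
Free resolutions come with a basis.
For a basis element $e$ we call $ge$ a \emph{cell} of \emph{height} $\chi(g)$.

\begin{Citation}[\cite{BR,Bie}]\label{cit:hom}
Let $P\to M$ be a free resolution over $\Z G$ that is finitely generated in degrees $\leq k$, where $G$ is finitely generated.
For $\chi\neq0$ the following are equivalent, and they define an open set of characters.
\begin{enumerate}
\item $M$ is of type $FP_k$ over $\Z G_\chi$.
\item There is a $\lambda$ such that each cycle of degree $<k$ of the augmented complex that is supported in heights $\geq0$ bounds a chain supported in heights $\geq-\lambda$.
\item $\widehat{\Z G}_\chi\otimes_{\Z G}P$ is exact in degrees $\leq k$.
\end{enumerate}
\end{Citation}

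For $M=\Z$ this set is $\Sigma^k(G;\Z)$.
Now let $G$ be of type $F_m$, let $X$ be a contractible free $G$-complex with cocompact $m$-skeleton, and let $h\colon X\to\R$ be continuous with $h(gx)=\chi(g)+h(x)$.
Then $\chi\neq0$ lies in $\Sigma^m(G)$ if the sets $h^{-1}([r,\infty))$ form an essentially $(m-1)$-connected system.
The set $\Sigma^0(G)$ consists of all non-zero characters.
Membership in any of these sets can be tested on a subgroup of finite index.

\begin{Citation}[{\cite{Ren}, \cite[Theorem 3.2]{MMV}}]\label{cit:htp}
Let $G$ be of type $F_m$.
\begin{enumerate}
\item $\Sigma^1(G)=\Sigma^1(G;\Z)$, and $\Sigma^m(G)=\Sigma^2(G)\cap\Sigma^m(G;\Z)$ for $m\geq2$.
\item $\chi\in\Sigma^m(G)$ if and only if some equivariant cellular map $X^{(m)}\to X^{(m)}$ strictly increases $h$ at every point.
\item A subgroup $H\geq[G,G]$ is of type $F_m$ if and only if all non-zero characters of $G$ that vanish on $H$ lie in $\Sigma^m(G)$.
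\item Let $G$ act cocompactly on an $(m-1)$-connected complex.
If $\chi$ restricts to an element of $\Sigma^m(G_\sigma)$ for every cell stabilizer $G_\sigma$, then $\chi\in\Sigma^m(G)$.
\end{enumerate}
\end{Citation}

Until Section~\ref{sec:final}, the letter $Q$ denotes a free abelian group of finite rank, and $E=Q\otimes\R$ carries a Euclidean metric.
For a finitely generated $\Z Q$-module $A$, let $\Delta(A)$ consist of $0$ and of all characters $\psi$ such that $A$ is not finitely generated over $\Z Q_\psi$.

\begin{Citation}[\cite{BS80,BS81,BG84}]\label{cit:BS}
Let $A$ be a finitely generated $\Z Q$-module.
\begin{enumerate}
\item A character $\psi\neq0$ lies outside $\Delta(A)$ if and only if some element of $\Z Q$ with support in $\{\psi>0\}$ acts as the identity on $A$.
\item $\Delta(A)$ is a finite union of rational polyhedral cones.
\item If $A$ is a non-zero ring on which $Q$ acts through a homomorphism $Q\to A^\times$, then $\Delta(A)=\{v|_Q\mid v\text{ a valuation of }A\}$.
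\end{enumerate}
\end{Citation}

By (1), $\Delta(A)$ can only shrink on passing to a subquotient.
Moreover, for $\psi\notin\Delta(A)$ a unit of the commutative ring $\widehat{\Z Q}_\psi$ annihilates $A$, so $A$ is of type $FP_\infty$ over $\Z Q_\psi$.
In the situation of (3), $A$ is integral over $\Z Q$.
Hence a valuation that vanishes on $Q$ is non-negative on $A$.

\begin{definition}
Let $\Delta\ni0$ be a closed cone of characters, not necessarily convex.
We write $\Delta_k$ for the set of sums of $k$ elements of $\Delta$, with $\Delta_0=\{0\}$.
The cone $\Delta$ is \emph{$m$-tame} if a sum of $m$ elements of $\Delta$ vanishes only when all summands do.
\end{definition}

\section{Tame actions on nilpotent groups}\label{sec:tame}

In this section $\Delta$ is an $m$-tame cone of characters of $Q$, and $\Gamma=N\rtimes Q$.
We assume that $N$ has a finite $Q$-invariant central series whose factors $A$ are finitely generated $\Z Q$-modules with $\Delta(A)\subseteq\Delta$.
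After refining the series, each factor is torsion-free or of prime exponent.
A character $\chi$ of $Q$ will be called \emph{admissible} if $\chi=0$ or $\chi\notin\Delta_m$.
In both cases,
\begin{equation}\label{eq:adm}
\delta_1,\dots,\delta_m\in\Delta\ \text{ and }\ \delta_1+\dots+\delta_m\in\R_{\geq0}\chi\quad\Longrightarrow\quad\delta_1=\dots=\delta_m=0 .
\end{equation}

\subsection{Pushing chains towards a convex set}

For $i=1,2$ let $G_i\to Q$ be an epimorphism from a finitely generated group, and let $P^i\to M_i$ be a free $\Z G_i$-resolution that is finitely generated in degrees $\leq k$.
Assume that $M_1$ is torsion-free or that $k=0$.
Then $C=P^1\otimes P^2$ resolves $M=M_1\otimes M_2$ in the degrees that concern us.
The cell $g_1e_1\otimes g_2e_2$ is \emph{located} at the image of $(g_1,g_2)$ in $E\times E$.

We call a $\Z G$-module \emph{$j$-good at $\psi$} if $j=-1$, or if $\psi\neq0$ and the module is of type $FP_j$ over $\Z G_\psi$.
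The following is a form of Meinert's inequality.

\begin{lemma}\label{lem:product}
Let $M_1$ be $i$-good at $\psi_1$ and let $M_2$ be $j$-good at $\psi_2$, where $i,j\leq k\leq i+j+1$.
Then $M$ is $k$-good at $(\psi_1,\psi_2)$.
\end{lemma}
\begin{proof}
Over their Novikov rings, $P^1$ and $P^2$ are homotopy equivalent to complexes of projectives in degrees $>i$ and $>j$, respectively.
Tensor these and extend scalars to the Novikov ring of $G_1\times G_2$.
\end{proof}

Fix a character $\chi$ of $Q$.
Let $K_\chi$ be the compact set of unit vectors $(\psi_1,\psi_2)$ with $\psi_1+\psi_2\in\R_{\geq0}\chi$, and put
\[
D_n=\{(x,y)\in E\times E\mid\chi(x)\geq0,\ \chi(y)\geq0,\ |x-y|\leq n\}.
\]
The inward unit normals of a closed convex set $D\supseteq D_0$ are bounded below on $D_0$, so they lie in $K_\chi$.
The next lemma adapts the method of~\cite{BS80,BR}.

\begin{lemma}\label{lem:push}
Suppose that $M$ is $k$-good at every point of $K_\chi$.
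Then there are $b>0$ and a finitely generated submodule $C'\leq C_{k+1}$ with the following property.
For every closed convex set $D\supseteq D_0$, with distance function $d$, there are additive maps $s\colon C_i\to C_{i+1}$ for $i\leq k$, with $s(C_k)\subseteq C'$, such that $s$ and $f=1-\partial s-s\partial$ satisfy:
\begin{enumerate}
\item $s$ vanishes on the cells located in $D$,
\item $s$ and $f$ move supports by at most $b$,
\item if $e$ is a cell with $d(e)\geq b$, then $d\leq d(e)-1$ on $\supp f(e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi\in K_\chi$.
Truncating a contraction of the Novikov complex gives a $\Z[G_1\times G_2]$-linear map $s_\psi$ such that $\varphi_\psi=1-\partial s_\psi-s_\psi\partial$ raises $\psi$ by more than $1$ in degrees $\leq k$.
The same map works near $\psi$, so finitely many of them suffice.
Let $C'$ contain their images in degree $k+1$.
Let $\lambda$ bound the distance by which $\partial$ and the maps $s_\psi$, $\varphi_\psi$ move supports in degrees $\leq k$.
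The map $s_{\psi,n}=s_\psi(1+\varphi_\psi+\dots+\varphi_\psi^{n-1})$ is a homotopy from $1$ to $\varphi_\psi^n$, and it lowers $\psi$ by at most $\lambda$.

Put $c_i=1+(k-i)(2\lambda+2)$.
By induction on $i$ we define $s$ in degree $i$ so that $f$ lowers $d$ by at least $c_i$ on all $i$-cells far enough from $D$, with bounds independent of $D$.
Let $e$ be an $i$-cell outside $D$, and let $\psi\in K_\chi$ point from $e$ to the nearest point of $D$.
The chain $z=e-s\partial e$ lies at bounded distance from $e$, and $\partial z=f\partial e$.
Set $s(e)=s_{\psi,n}(z)$.
Then
\[
f(e)=\varphi_\psi^n(z)+s_{\psi,n}(f\partial e).
\]
We choose $n$, depending only on $i$, so that $\psi\geq\psi(e)+c_i+1$ on the first summand.
Now all chains involved lie in a ball of fixed radius around $e$.
If $d(e)$ is large, then $d+\psi$ differs from its value at $e$ by at most $1$ on this ball.
By induction $d\leq d(e)+\lambda-c_{i-1}$ on $f\partial e$.
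Hence $\psi\geq\psi(e)+c_{i-1}-2\lambda-1=\psi(e)+c_i+1$ on the second summand as well.
So $d\leq d(e)-c_i$ on $f(e)$.
\end{proof}

\begin{corollary}\label{cor:push}
Under the hypothesis of Lemma~\ref{lem:push}, $M$ is of type $FP_k$ over $\Z G_\chi$, where $G=G_1\times_QG_2$.
\end{corollary}
\begin{proof}
Let $D$ be a closed metric neighborhood of $D_0$.
If $c$ is a chain of degree $\leq k$ with $\partial c$ supported in $D$, then $f^n(c)$ has the same boundary, and it is supported within distance $2b$ of $D$ for large $n$.
In degrees $\leq k$, the cells in a neighborhood of $D_0$ lie in a finitely generated free $\Z G_\chi$-subcomplex, and each such subcomplex lies in a neighborhood of $D_0$.
So these subcomplexes exhaust $C$ in degrees $\leq k$, and their reduced homology is essentially trivial in degrees $<k$.
The claim follows from the Bieri--Eckmann criterion as in~\cite[Theorem 2.2]{Bro87}.
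\end{proof}

\subsection{Homological finiteness}

\begin{proposition}\label{prop:FP}
If $\chi$ is admissible, then $\Z$ is of type $FP_m$ over $\Lambda=\Z\Gamma_\chi$.
\end{proposition}
\begin{proof}
Let $I_N$ be the kernel of $\Z[\Gamma/Q]=\Z N\to\Z$.
Since $\Z[\Gamma/Q]=\Lambda\otimes_{\Z Q_\chi}\Z$ is of type $FP_\infty$, the claim says that $I_N$ is of type $FP_{m-1}$ over $\Lambda$.
Each factor of $N$ is finitely generated over $\Z Q_\chi$.
So $N$ is generated by finitely many $Q_\chi$-orbits, which settles the case $m=1$.

For $m\geq2$ we use induction on $m$, and then on the length of the central series.
Let $A\leq N$ be its last term, and let bars denote reduction modulo $A$.
Choose a free $\Lambda$-resolution $\varepsilon\colon P^+\to I_N$ that is finitely generated in degrees $\leq m-2$.
Then $P=\Z\Gamma\otimes_\Lambda P^+$ resolves $I_N$ over $\Z\Gamma$, and $P^+$ is spanned by its cells of height $\geq0$.
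Let $\pi\leq P^+_{m-2}$ be the module of cycles of the augmented complex.

\emph{Step 1: $\pi/I_A\pi$ is finitely generated over $\Lambda$.}
Let $1\leq j\leq m$.
Lemma~\ref{lem:product} and Corollary~\ref{cor:push}, with $k=0$, show inductively that $A^{\otimes j}$ is finitely generated over $\Z Q$ with $\Delta(A^{\otimes j})\subseteq\Delta_j$.
The same then holds for $H_j(A)$, which is a subquotient of a finite sum of modules $A^{\otimes i}$ with $i\leq j$.
Indeed, $H_j(A)=\bigwedge^jA$ if $A$ is torsion-free.
If $A$ has exponent $p$, then $H_j(A)$ embeds in $H_j(A;\mathbb{F}_p)$, which is a sum of products of exterior and divided powers, and a single divided power for $p=2$; see~\cite[V.6]{Bro82}.

For $(\psi_1,\psi_2)\in K_\chi$ we have $\psi_1\notin\Delta_{m-j}$ or $\psi_2\notin\Delta_j$ by~\eqref{eq:adm}.
So Corollary~\ref{cor:push} applies to the $\bar\Gamma$-module $\Z$ and the $Q$-module $H_j(A)$.
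It shows that $H_j(A)$, with trivial $\bar N$-action, is of type $FP_{m-j}$ over $\bar\Lambda$.

The free $\bar\Lambda$-complex $\bar P^+=P^+/I_AP^+$ has homology $H_j(A;I_N)$.
This is $H_{j+1}(A)$ for $j\geq1$, and an extension of $I_{\bar N}$ by $H_1(A)$ for $j=0$.
Hence it is of type $FP_{m-1-j}$ for $0\leq j\leq m-1$, and $\bar P^+$ is homotopy equivalent to a free complex that is finitely generated in degrees $\leq m-1$.
The same holds for the quotient of $\bar P^+$ by its $(m-2)$-skeleton.
The lowest homology module of this quotient is therefore finitely generated, and it is $\pi/I_A\pi$.

\emph{Step 2: $I_A\pi\subseteq\partial W$ for a finitely generated $\Lambda$-submodule $W\leq P_{m-1}$.}
Define $P_A^+\subseteq P_A\to I_A$ in the same way for $A\rtimes Q$, and let $\iota\colon P_A\to P$ lift the inclusion $I_A\to I_N$.
We claim that Lemma~\ref{lem:push} applies to $C=P_A\otimes P$ with $k=m-2$.
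Given $(\psi_1,\psi_2)\in K_\chi$, let $i_l$ be the least $i\in\{1,\dots,m\}$ with $\psi_l\in\Delta_i$, or $m$ if there is none.
Then $i_1+i_2\geq m+1$ by~\eqref{eq:adm}.
By induction on $m$, the module $I_A$ is $(i_1-2)$-good at $\psi_1$, and $I_N$ is $(i_2-2)$-good at $\psi_2$.
The claim follows from Lemma~\ref{lem:product}.

Since $A$ is central, multiplication is a homomorphism $G=(A\times N)\rtimes Q\to\Gamma$, and
\[
\mu\colon C\to P,\quad x\otimes y\mapsto\varepsilon(x)\,y-\varepsilon(y)\,\iota(x)
\]
is an equivariant chain map that vanishes on $H_0$.
Here $\varepsilon$ is zero in positive degrees.
So $\mu=\partial\theta+\theta\partial$ for some equivariant $\theta$.

Let $x\in(P_A^+)_0$ and $\sigma\in\pi$.
The cycle $x\otimes\sigma$ is supported in some $D_n$, and $\mu(x\otimes\sigma)=\varepsilon(x)\sigma$.
Each $D_{i+1}$ lies within distance $1$ of $D_i$.
Applying the maps $f$ of Lemma~\ref{lem:push} for $D_{n-1},\dots,D_0$ in turn, we get $x\otimes\sigma=z+\partial c$, where the cycle $z$ is supported within distance $2b$ of $D_0$, and $c\in C'$ is supported within distance $3b+1$ of $D_n$.
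Thus
\[
\varepsilon(x)\sigma=\partial(\theta z+\mu c).
\]
The cycle $z$ lies in a fixed finitely generated $\Z G_\chi$-module.
The cells of $c$ involve only a fixed finite set of basis elements, and the heights of both their factors are uniformly bounded below.
By the formula for $\mu$, the chain $\theta z+\mu c$ therefore lies in a finitely generated $\Lambda$-module that does not depend on $x$ and $\sigma$.

By the two steps, we can enlarge $W$ so that $\pi\subseteq\partial W$.
For $\chi=0$ this says that $\pi$ is finitely generated, as required.
For $\chi\neq0$ we may consequently replace $P_{m-1}$ by a finitely generated free summand that contains $W$ and has the same image under $\partial$.
Then Citation~\ref{cit:hom}(2) finishes the proof.
\end{proof}

\subsection{Homotopical finiteness}

\begin{theorem}\label{thm:tame}
The group $\Gamma$ is of type $F_m$, and every character of $Q$ outside $\Delta_m$ lies in $\Sigma^m(\Gamma)$.
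\end{theorem}
\begin{proof}
By Proposition~\ref{prop:FP} and Citation~\ref{cit:htp}(1) we may assume $m=2$.
Let $\chi$ be admissible, and let $Y$ be a finite family that generates $N$ as a $Q$-group.
We consider words in letters ${}^qy$, where $q\in Q$ and $y\in Y$, and give ${}^qy$ the height $\chi(q)$.
For a finite set $\mathcal{R}$ of relators of $N$, let $N(\mathcal{R},r)$ be presented by the letters of height $\geq-r$ and by those $Q$-translates of elements of $\mathcal{R}$ that involve only such letters.
We show:
\begin{itemize}
\item[$(\ast)$] For some $\mathcal{R}$ and $r\geq 0$, every relator of $N$ in letters of height $\geq0$ is trivial in $N(\mathcal{R},r)$.
\end{itemize}
For $\chi=0$ this means that $\Gamma$ is finitely presented.
Given this and $\chi\in\Sigma^1(\Gamma)$, for $\chi\neq0$ it means that $\chi\in\Sigma^2(\Gamma)$.
In particular $(\ast)$ does not depend on $Y$.
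We use induction on the length of the central series, and assume that a subfamily $Y_A$ generates its last term $A$ as a module.

First we arrange that $[{}^qa,{}^{q'}y]=1$ in $N(\mathcal{R},r)$ whenever $a\in Y_A$, $y\in Y$, and $\chi(q),\chi(q')\geq0$.
Let $(\psi_1,\psi_2)\in K_\chi$, so that $\psi_1\notin\Delta$ or $\psi_2\notin\Delta$.
In the first case each $a\in Y_A$ equals a word in letters ${}^qa'$ with $a'\in Y_A$ and $\psi_1(q)>2$.
In the second case each $y\in Y$ equals a word in letters ${}^qy'$ with $\psi_2(q)>2$.
By compactness finitely many such relations suffice, and we put them into $\mathcal{R}$.
Locate the commutator $[{}^qa,{}^{q'}y]$ at $(q,q')$.
As in Lemma~\ref{lem:push}, there is a $b$ with the following property for all $n$.
If a commutator has distance between $b$ and $b+1$ from $D_n$, then rewriting one of its entries shows that it follows from commutators within distance $b$ of $D_n$.
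Add the finitely many orbits of commutators within distance $b$ of $D_0$ to $\mathcal{R}$.
By induction on $n$, all commutators within distance $b$ of $D_n$ vanish in $N(\mathcal{R},r)$, for an $r$ independent of $n$.

Next we lift the relators provided by $(\ast)$ for $N/A$, correcting them by words in the letters ${}^qa$.
After increasing $r$, every relator of $N$ in heights $\geq0$ becomes equal to a product of commuting letters ${}^qa^{\pm1}$ whose heights are uniformly bounded below.
Since $A$ is of type $FP_1$ over $\Z Q_\chi$, finitely many further relators and a further increase of $r$ make all these products trivial.
\end{proof}

\section{Endomorphisms and mapping tori}\label{sec:tori}

Fix a character $\chi\neq0$ of $Q$.
For a group $\Gamma=N\rtimes Q$ of type $F_m$, take a $K(\Gamma,1)$ with finite $m$-skeleton.
Let $Y$ be its cover with deck group $Q$, and let $h\colon Y\to\R$ be a height function for $\chi$.
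A $Q$-equivariant homomorphism $\varphi\colon N\to N'$ between two such groups determines a $Q$-homotopy class of $Q$-maps $Y\to Y'$.

\begin{definition}
The \emph{shift} of a cellular $Q$-map $g\colon Y\to Y'$ is the minimum of $h'\circ g-h$ on $Y^{(m)}$.
We let $\sh(\varphi)\in\R\cup\{\infty\}$ be the supremum of the shifts of the maps that represent $\varphi$.
For an endomorphism $\varphi$ we put
\[
\rho(\varphi)=\lim_{n\to\infty}\frac{\sh(\varphi^n)}{n}=\sup_{n\geq1}\frac{\sh(\varphi^n)}{n}.
\]
\end{definition}

The limit exists because $\sh(\varphi\varphi')\geq\sh(\varphi)+\sh(\varphi')$.
By Citation~\ref{cit:htp}(2), $\sh(\id)=\infty$ if $\chi\in\Sigma^m(\Gamma)$, and $\sh(\id)=0$ otherwise.
In the second case $\rho(\varphi)$ is finite for every automorphism $\varphi$.

For an endomorphism $\varphi$, let $N[\varphi^{-1}]$ be the direct limit of $N$ along $\varphi$.
The \emph{mapping torus} of $\varphi$ is the group $\Gamma_\varphi=N[\varphi^{-1}]\rtimes(Q\times\langle\tau\rangle)$, where $\tau$ acts as $\varphi$.
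It is again of type $F_m$.
Let $\chi_r$ be the extension of $\chi$ with $\chi_r(\tau)=r$.

\begin{proposition}\label{prop:torus}
Let $\varphi$ be a $Q$-equivariant endomorphism of $N$.
\begin{enumerate}
\item If $r<\sh(\varphi)$, then $\chi_r\in\Sigma^m(\Gamma_\varphi)$. In particular this holds for all $r$ if $\chi\in\Sigma^m(\Gamma)$.
\item If $r=\rho(\varphi)$ is finite, then $\chi_r\notin\Sigma^m(\Gamma_\varphi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $g$ represent $\varphi$, and let $T$ be the mapping telescope of
\[
\cdots\to Y_{-1}\xrightarrow{g}Y_0\xrightarrow{g}Y_1\to\cdots,\qquad Y_i=Y.
\]
It covers a $K(\Gamma_\varphi,1)$ with finite $m$-skeleton, and $\tau Y_{i+1}=Y_i$.
We get a height function for $\chi_r$ by taking $h-ir$ on $Y_i$ and interpolating linearly.
If the shift of $g$ exceeds $r$, then the time one map of the flow along $T$ raises all points of $T^{(m)}$.
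This proves (1).

Let $r=\rho(\varphi)$ and suppose that $\chi_r\in\Sigma^m(\Gamma_\varphi)$.
Then some equivariant cellular map $f\colon T^{(m)}\to T^{(m)}$ raises heights by at least $1$ and is equivariantly homotopic to the inclusion.
The homotopy changes the telescope coordinate by at most some integer $B\geq1$.
Let $\epsilon=1/(4B)$.
Choose $k$ and a map $g_k$ that represents $\varphi^k$ and has shift at least $k(r-\epsilon)$.
By homotopy extension there is a cellular $Q$-retraction $T[0,k]\to Y_k$ that restricts to $g_k$ on $Y_0$.
On the $m$-skeleton it lowers heights by at most some $c$.

Let $k$ divide $n$.
Composing translates of this retraction gives a $Q$-retraction $p\colon T[-Bn,Bn]\to Y_{Bn}$ that lowers heights on the $m$-skeleton by at most $c+2Bn\epsilon$.
On $Y_0^{(m)}$, the map $f^n$ is $Q$-homotopic to the inclusion within $T[-Bn,Bn]$.
Hence $pf^n\colon Y_0^{(m)}\to Y_{Bn}$ extends to a map representing $\varphi^{Bn}$, and
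\[
\sh(\varphi^{Bn})\geq Bnr+n-c-n/2 .
\]
For large $n$ this contradicts $\sh(\varphi^{Bn})\leq Bnr$.
\end{proof}

Applying (2) to automorphisms repeatedly gives the following known fact, compare~\cite{KM}.

\begin{corollary}\label{cor:extend}
Let $Q\times\Z^d$ act on $N$, and let $N\rtimes Q$ be of type $F_m$.
If $\chi\notin\Sigma^m(N\rtimes Q)$, then some extension of $\chi$ to $Q\times\Z^d$ lies outside $\Sigma^m(N\rtimes(Q\times\Z^d))$.
\end{corollary}

We also need to dispose of the characters that do not factor through $Q$; compare~\cite{Mei} for the homological invariants.

\begin{lemma}\label{lem:nonvanishing}
Let $\Gamma=N\rtimes Q$ be of type $F_m$ with $N$ nilpotent.
Then every character $\psi$ with $\psi(N)\neq0$ lies in $\Sigma^m(\Gamma)$.
\end{lemma}
\begin{proof}
Let $X$ be as in Section~\ref{sec:background}, and pick $u\in N$ with $\psi(u)>0$.
We construct equivariant cellular maps $g_n\colon X^{(m)}\to X^{(m)}$, for $n\geq1$, that send fixed representatives of the orbits of $k$-cells into $u^nN_kB_k$.
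Here $N_k\leq N\cap\ker\psi$ is finitely generated, $B_k$ is a finite subcomplex, and neither depends on $n$.
On the representing vertices put $g_n(x)=u^nx$.
For $\gamma\in\Gamma$, all elements $u^{-n}\gamma u^n\gamma^{-1}$ lie in the finitely generated group $\langle u,\gamma u\gamma^{-1}\rangle\cap\ker\psi$.
So the boundaries of the representing $(k+1)$-cells are mapped into $u^nN_{k+1}B'$ for suitable $N_{k+1}$ and finite $B'$.
The group $N_{k+1}$ is of type $F_\infty$.
By Brown's criterion~\cite{Bro87} these spheres can therefore be filled in $u^nN_{k+1}B_{k+1}$ for some finite $B_{k+1}$.
For large $n$ the map $g_n$ raises all heights, and Citation~\ref{cit:htp}(2) applies.
\end{proof}

\section{The opposition complex}\label{sec:opp}

Let $\Phi^+$ be the set of positive roots.
For $\beta=\sum_{\alpha\in\Pi}n_\alpha(\beta)\alpha$ we write $|\beta|=\sum_\alpha n_\alpha(\beta)$ and $\supp\beta=\{\alpha\mid n_\alpha(\beta)>0\}$.
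Over any ring $A$, each element of $\cU(A)$ is uniquely a product $\prod_{\beta\in\Phi^+}x_\beta(a_\beta)$ in a fixed order.
Chevalley's commutator formula has the following consequences.
The filtration by $|\beta|$ is a central series.
The coordinates $a_\alpha$ with $\alpha\in\Pi$ are homomorphisms.
For $I\subseteq\Pi$, the roots with support in $I$ define a retract $\cU_I(A)$ of $\cU(A)$.
Finally, the monoid $A^\Pi$ acts on $\cU(A)$, with $(t_\alpha)$ multiplying $a_\beta$ by $\prod_\alpha t_\alpha^{n_\alpha(\beta)}$.
In particular, each $f\in A$ gives an endomorphism
\[
[f]\colon\cU(A)\to\cU(A),\quad x_\beta(a)\mapsto x_\beta(f^{|\beta|}a),
\]
and the direct limit of $\cU(A)$ along $[f]$ is $\cU(A[1/f])$.

\begin{definition}
For $\emptyset\neq I\subseteq\Pi$, let $\Opp_I(A)$ be the $(|I|-1)$-dimensional complex whose simplices are the cosets $u\,\cU_J(A)$ with $u\in\cU_I(A)$ and $J\subsetneq I$, ordered by reverse inclusion.
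\end{definition}

This is a coset complex in the sense of Abels and Holz~\cite{AH}.
Over a field it is the complex opposite a chamber in the spherical building, which Abramenko~\cite{Abr} proved to be spherical for classical types and large fields.
We combine general position with the proof of the Solomon--Tits theorem.

\begin{proposition}\label{prop:opp}
If $L$ is a local ring with infinite residue field $k$, then $\Opp_I(L)$ is $(|I|-2)$-connected.
\end{proposition}
\begin{proof}
We may assume $I=\Pi$.
Let $\cG$ be the ambient group scheme, let $W$ be its Weyl group with longest element $w_0$, and let $\cB^-=\cU^-\rtimes\cT$ be the opposite Borel subgroup.
Let $\cP_J\geq\cB^-$ be the parabolic subgroup of type $J$, and consider the complex of all cosets $g\cP_J(L)$ with $J\subsetneq\Pi$.
Denote its chamber $\cB^-(L)$ by $c$, and let $\mathbb{A}$ be the subcomplex with chambers $wc$, $w\in W$.
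Since $\cU(L)\cap\cP_J(L)=\cU_J(L)$, we can identify $\Opp_\Pi(L)$ with the subcomplex whose chambers are the $gc$ with $g\in\Omega(L)$, where $\Omega=\cU\cB^-$ is the big cell.

We first show that any finite union of complexes $b\mathbb{A}$ with $b\in\cU^-(L)$ is shellable, and hence $(|\Pi|-2)$-connected.
Order its chambers $bwc$ by the length of $w$, and consider a face $bw\cP_J(L)$.
If $w$ is not minimal in $wW_J$, this face lies in an earlier chamber of $b\mathbb{A}$.
Suppose that $w$ is minimal and that the face lies in $b'w'c$, where $w'$ is not longer than $w$.
The Bruhat decomposition over $k$ gives $w'=w$.
As $w$ keeps the positive roots with support in $J$ positive,
\[
b^{-1}b'\in\cU^-(L)\cap w\cP_J(L)w^{-1}=\cU^-(L)\cap w\cB^-(L)w^{-1}.
\]
So $b'w'c=bwc$.
Thus $bwc$ meets the earlier chambers exactly in the panels given by the descents of $w$, and we have a shelling.

Now let $u_1,\dots,u_n\in\cU(L)$.
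Over $k$, the closure of each double coset $\cU^-w\cB^-$ contains $1$, so the double coset meets $\Omega$.
Therefore
\[
O=\{b\in\cU^-_k\mid bw\in\Omega\text{ for all }w\in W\}
\]
is open and dense in $\cU^-_k$, and $Ow_0\cB^-$ is open and dense in $\cG_k$.
As $k$ is infinite and $\Omega$ is open in an affine space, there is a $g\in\Omega(L)$ such that every $u_i^{-1}g$ reduces into $Ow_0\cB^-$.
Since $L$ is local, $u_i^{-1}g\in b_iw_0\cB^-(L)$ for some $b_i\in\cU^-(L)$ with $b_iw\in\Omega(L)$ for all $w$.
So $u_ib_i\mathbb{A}$ lies in $\Opp_\Pi(L)$ and contains $u_ic$.
Moreover it has the form $gb_i'\mathbb{A}$ with $b_i'\in\cU^-(L)$.
Hence every finite subcomplex of $\Opp_\Pi(L)$ lies in a $(|\Pi|-2)$-connected one.
\end{proof}

\section{The positive direction}\label{sec:pos}

In this section we fix a ring $R$ and a homomorphism $Q\to R^\times$.
We assume that $R$ is a finitely generated $\Z Q$-module and that $\Delta(R)$ is $m$-tame.
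Our aim is the sharp bound for $\Sigma^m(\cU(R)\rtimes Q^\Pi)$.

\subsection{Auxiliary groups}

For a finite set $F\subseteq R$, let $R_F=R[F^{-1}]$ and $Q_F=Q\times\Z^F$.
The group $Q_F$ maps to $R_F^\times$, the generator indexed by $f$ going to $f$.
Put
\[
\Gamma_F=\cU(R_F)\rtimes Q_F^\Pi .
\]
Then $\Gamma_{F\cup\{f\}}$, for $f\notin F$, arises from $\Gamma_F$ by forming the mapping torus of $[f]$, followed by $|\Pi|-1$ mapping tori of automorphisms.

Let $z_0,\dots,z_s$ be variables.
Let $N_F\leq\cU(R_F[z_0,\dots,z_s])$ be the subgroup in which each coordinate $a_\beta$ is homogeneous of degree $|\beta|$.
For $e=(e_0,\dots,e_s)\in R^{s+1}$, the substitution $z_i\mapsto e_iz_i$ is an endomorphism $[e]$ of $N_F$.
Its mapping torus is
\[
G_{F,e}=N_{F,e}\rtimes(Q_F^\Pi\times\langle\tau\rangle),\qquad
N_{F,e}=\prod_{(\beta,\mu)}x_\beta\bigl(R_F[1/e^\mu]\,z^\mu\bigr).
\]
Here $(\beta,\mu)$ runs over the pairs of a positive root and a multi-index of degree $|\beta|$.
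Each root $\beta$ is viewed as a homomorphism $Q_F^\Pi\to R_F^\times$.

\begin{lemma}\label{lem:weak}
Let $N'\leq N_{F,e}$ be a subgroup that is the product of the factors indexed by some set $\Psi$ of pairs.
Then $G'=N'\rtimes(Q_F^\Pi\times\langle\tau\rangle)$ is of type $F_m$.
If a non-zero character $(\xi,r)$ of $Q_F^\Pi\times\langle\tau\rangle$ lies outside $\Sigma^m(G')$, then
\[
\xi=\sum_jw_j\circ\beta_j\quad\text{and}\quad r=\sum_jw_j(e^{\mu_j})
\]
for at most $m$ pairs $(\beta_j,\mu_j)\in\Psi$ and valuations $w_j$ of $R_F[1/e^{\mu_j}]$.
The corresponding statements without $\tau$ hold for $N_F\rtimes Q_F^\Pi$ and for the groups $\cU_I(R_F)\rtimes Q_F^\Pi$.
\end{lemma}
\begin{proof}
The rings $R_F[1/e^\mu]$ are finitely generated modules over $Q_F^\Pi\times\langle\tau\rangle$.
By Theorem~\ref{thm:tame} and Citation~\ref{cit:BS}(3), it suffices to show that the characters $(w\circ\beta,w(e^\mu))$ form an $m$-tame cone.
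Suppose that $m$ of them add up to zero.
On the diagonal copy of $Q$ this reads $\sum_j|\beta_j|\,w_j|_Q=0$.
So each $w_j$ vanishes on $Q$ and is non-negative on $R$.
Then all summands are non-negative on the remaining generators, and hence zero.
\end{proof}

\begin{lemma}\label{lem:finite-stage}
Let $\fp\subseteq R$ be a prime ideal with infinite residue field, and let $k\leq\min\{|I|-2,m-1\}$.
Then there is a $d\in R\setminus\fp$ such that $\Opp_I(A)$ is $k$-connected for every localization $A$ of $R[1/d]$.
\end{lemma}
\begin{proof}
For $k=-1$ there is nothing to prove.
Suppose that $d$ works for $k-1$, and put $F=\{d\}$.
The group $\cU_I(R_F)\rtimes Q_F^\Pi$ acts cocompactly on the $(k-1)$-connected complex $\Opp_I(R_F)$.
This group and all stabilizers are of type $F_{k+1}$ by Lemma~\ref{lem:weak}.
So the Borel construction has finite $k$-skeleton up to homotopy, and $\Opp_I(R_F)$ can be made $k$-connected by attaching finitely many free orbits of $(k+1)$-cells; see~\cite[Chapters 6--8]{Geo}.
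By Proposition~\ref{prop:opp} the attaching spheres are null-homotopic in $\Opp_I(R_\fp)$, hence in $\Opp_I(R[1/dd'])$ for some $d'\notin\fp$.
So all $k$-spheres of $\Opp_I(R_F)$ are null-homotopic there.

If $A$ is a localization of $R[1/dd']$, then $\Opp_I(A)$ is a direct limit of copies of $\Opp_I(R_F)$ along maps $[t]$ with $t$ invertible in $A$.
Up to such an automorphism $[t]$, every $k$-sphere in $\Opp_I(A)$ therefore comes from $\Opp_I(R_F)$, and it is null-homotopic.
\end{proof}

\subsection{Inverting elements}

The next lemma provides the elements that can be inverted.

\begin{lemma}\label{lem:crt}
Let $\xi$ be a character of $Q_F^\Pi$ in $\Sigma^{m-1}(\Gamma_F)\setminus\Sigma^m(\Gamma_F)$, and let $f_0,\dots,f_m\in R_F$ be pairwise comaximal.
Then $\rho([f_j])<\infty$ for some $j$.
\end{lemma}
\begin{proof}
Write $U=\cU(R_F)$, and let $Y$ be the $Q_F^\Pi$-complex attached to $\Gamma_F$ in Section~\ref{sec:tori}.
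All maps and homotopies below are equivariant and cellular.
For $J\subseteq\{0,\dots,m\}$ put $f_J=\prod_{j\in J}f_j$.
Consider the diagram with a copy $U_J$ of $U$ for each $J\neq\emptyset$, and with the maps $[f_{J\setminus J'}]\colon U_J\to U_{J'}$ for $J'\subseteq J$.
Let $W$ be the homotopy colimit of the classifying spaces.
We build it from one piece $\sigma_J\times Y$ for each $J$, where $\sigma_J$ is the simplex with vertex set $J$.
The maps $[f_J]\colon U_J\to U$ induce a map $p\colon W\to Y$.

The homotopy fiber $Z_J$ of $[f_J]$ has $U/[f_J]U$ as its set of components, and each component is a $K(\ker[f_J],1)$.
If $f$ and $g$ are comaximal, then $U=[f]U\cdot[g]U$ by induction along the central series.
Looking at coordinates, we also have $[f]U\cap[g]U=[fg]U$, and $([g],[f])$ is an isomorphism $\ker[fg]\to\ker[f]\times\ker[g]$.
So the natural map $Z_J\to\prod_{j\in J}Z_{\{j\}}$ is a homotopy equivalence.
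The homotopy fiber of $p$ is thus the join $Z_{\{0\}}\ast\dots\ast Z_{\{m\}}$, which is $(m-1)$-connected.
Hence $p$ has a homotopy section $Y^{(m)}\to W^{(m)}$.

We claim that there is a constant $c$ such that
\begin{equation}\label{eq:min}
\sh([t])\geq\min_j\,\sh([tf_j])-c\qquad\text{for all }t\in R_F.
\end{equation}
Extend the height function to $W$, and let $W_k$ be the union of the pieces with $\dim\sigma_J\leq k$.
Since $\xi\in\Sigma^{m-1}$, there is a homotopy $H_u\colon Y\to Y$ with $H_0=\id$ such that $H_1$ raises $Y^{(m-1)}$ by as much as we like.
Let $k\geq1$, and identify each $k$-simplex $\sigma_J$ with a unit ball.
Define $g\colon W_k\to W_k$ to be the identity on $W_{k-1}$, and on $\sigma_J\times Y$ by
\[
g(x,y)=\begin{cases}(2x,H_1(y))&\text{if }|x|\leq1/2,\\ (x/|x|,H_{2-2|x|}(y))&\text{if }|x|\geq1/2.\end{cases}
\]
Then $g$ is homotopic to the identity relative to $W_{k-1}$.
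The $m$-skeleton of $W_k$ outside $W_{k-1}$ only involves $Y^{(m-1)}$.
So each point of $W_k^{(m)}$ is either raised by at least $1$, or sent into $W_{k-1}$ and lowered by at most a constant $c_k\geq0$.
Consequently, if a map $q\colon W\to Y$ has shift at least $a\in\R$ on $W_{k-1}$, then $qg^n$ has shift at least $a-c_k$ on $W_k$ for large $n$.

Now let $q$ be $p$ followed by a map representing $[t]$.
On the $j$-th copy of $Y$ in $W_0$ it represents $[tf_j]$.
Given $a<\min_j\sh([tf_j])$, we can thus homotope $q$ to have shift at least $a$ on $W_0$, and then to have shift at least $a-\sum_kc_k$ on $W$.
Composing with the section proves~\eqref{eq:min}.

Suppose that $\rho([f_j])=\infty$ for all $j$.
Then there is a $c'$ with $\sh([f_j]^n)\geq(c+1)n-c'$ for all $j$ and all $n\geq0$.
So every product $t$ of $n$ factors from $f_0,\dots,f_m$ satisfies $\sh([t])\geq(c+1)n-(m+1)c'$.
Applying~\eqref{eq:min} $n$ times gives $0=\sh(\id)\geq n-(m+1)c'$ for all $n$, which is absurd.
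\end{proof}

\subsection{Valuations in the limit}

\begin{lemma}\label{lem:compact}
Let $n\leq m$, let $\beta_1,\dots,\beta_n\in\Phi^+$, and let $w_j^k$ be valuations of $R$ such that $\sum_{j=1}^nw_j^k\circ\beta_j$ is independent of $k\in\mathbb{N}$ on $Q^\Pi$.
Then along a subsequence each $w_j^k$ converges pointwise to a valuation of $R$.
\end{lemma}
\begin{proof}
The sum $\sum_j|\beta_j|\,w_j^k|_Q$ is constant.
Since $\Delta(R)$ is a closed $m$-tame cone, its summands stay bounded.
As $R$ is integral over $\Z Q$, the values $w_j^k(f)$ are then bounded below for each $f\in R$.
The ring $R$ is countable, so a diagonal argument applies.
\end{proof}

\begin{lemma}\label{lem:indep}
Let $L$ be a ring with finitely many maximal ideals.
\begin{enumerate}
\item A valuation of $L$ that vanishes on $L^\times$ is non-negative.
\item Let $w_1,\dots,w_n$ be valuations of $L$ that are non-zero on $L^\times$, none being a positive multiple of another.
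Then their restrictions to $L^\times$ are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\in L$.
The elements $u_p=1+f+\dots+f^{p-1}$, with $p$ prime, are pairwise comaximal in $\Z[f]$.
So almost all of them are units of $L$.
Moreover, any valuation $w$ satisfies $w(u_p)=(p-1)\min\{0,w(f)\}$ for almost all $p$.
Hence a linear relation $\sum_ja_jw_j=0$ on $L^\times$ implies
\begin{equation}\label{eq:kink}
\sum_ja_j\min\{0,w_j(f)\}=0\qquad\text{for all }f\in L.
\end{equation}
This proves (1).
In (2), suppose that $w_i=cw_j$ on $L^\times$ for some $i\neq j$.
Then~\eqref{eq:kink} forces $c>0$.
Multiplying $f$ by units of very negative value, we get $w_i=cw_j$ on $L$, which is excluded.
So the $w_j$ have distinct kernels in $L^\times\otimes\R$.
On this space the left side of~\eqref{eq:kink} fails to be differentiable along $\ker w_j$ unless $a_j=0$.
\end{proof}

\subsection{The sharp bound}

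\begin{theorem}\label{thm:pos}
The group $\Gamma=\cU(R)\rtimes Q^\Pi$ is of type $F_m$.
Every non-zero character $\chi\notin\Sigma^m(\Gamma)$ is a sum of at most $m$ characters $v\circ\alpha$, with $v$ a valuation of $R$ and $\alpha\in\Pi$.
\end{theorem}
\begin{proof}
The first claim is part of Lemma~\ref{lem:weak}.
By Lemma~\ref{lem:nonvanishing}, $\chi$ is a character of $Q^\Pi$.
After decreasing $m$ we may assume $\chi\in\Sigma^{m-1}(\Gamma)$.

\emph{Step 1: Passing to a semilocal ring.}
Suppose that $\chi$ has been extended to a character in $\Sigma^{m-1}(\Gamma_F)\setminus\Sigma^m(\Gamma_F)$, and that $f_0,\dots,f_m\in R$ are pairwise comaximal in $R_F$.
By Lemma~\ref{lem:crt}, Proposition~\ref{prop:torus}, and Corollary~\ref{cor:extend}, it extends further to such a character of $\Gamma_{F\cup\{f_j\}}$ for some $j$.
As $R$ is countable, we obtain finite sets $F_1\subseteq F_2\subseteq\cdots$ and compatible extensions $\xi^k\notin\Sigma^m(\Gamma_{F_k})$ of $\chi$ such that $S=\bigcup_kF_k$ meets every $(m+1)$-tuple in $R$ that is pairwise comaximal in $L=R[S^{-1}]$.

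Constant tuples show that $S$ is the set of all elements of $R$ that become units in $L$.
Furthermore, $L$ has at most $m$ maximal ideals.
Indeed, given distinct maximal ideals $\fm_0,\dots,\fm_m$, we could successively choose $f_j\in\fm_j$ congruent to $1$ modulo $f_0\cdots f_{j-1}$ and modulo $\fm_{j+1},\dots,\fm_m$.
These would be $m+1$ pairwise comaximal non-units.

By Lemma~\ref{lem:weak} each $\xi^k$ is a sum of at most $m$ terms $w_j^k\circ\beta_j$, and along a subsequence the roots do not depend on $k$.
Lemma~\ref{lem:compact} provides limit valuations.
They are finite on $S$, because $\sum_j|\beta_j|\,w_j^k(f)$ is eventually constant for $f\in S$.
So they are valuations of $L$.
We discard those that vanish on $L^\times$ and collect proportional ones.
This gives valuations $v_1,\dots,v_s$ as in Lemma~\ref{lem:indep}(2), non-empty sets $I_1,\dots,I_s\subseteq\Pi$, and numbers $c_{i\alpha}>0$ with
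\begin{equation}\label{eq:xi}
\xi^k=\sum_{i=1}^s\sum_{\alpha\in I_i}c_{i\alpha}\,v_i\circ\alpha\qquad\text{for all }k.
\end{equation}
It suffices to prove $\sum_i|I_i|\leq m$.
Assume that $\sum_i|I_i|\geq m+1$.

\emph{Step 2: Separating the valuations.}
The prime ideal $\fp_i=v_i^{-1}(\infty)$ of $L$ has infinite residue field, because this field carries a non-trivial valuation.
Let $d_i\in R$ be provided by Lemma~\ref{lem:finite-stage} for $I_i$, the preimage of $\fp_i$, and the degree $\min\{|I_i|-2,m-1\}$.
Passing to a multiple, we may assume that $d_i$ lies in all maximal ideals of $L$ other than $\fp_1,\dots,\fp_s$, while still $v_i(d_i)<\infty$.
By Lemma~\ref{lem:indep} there are units $u_i\in L^\times$ with $v_i(u_i)<0<v_l(u_i)$ for $l\neq i$.
Put $e_0=1$ and $e_i=d_iu_i^a$ for a large integer $a$.
Then
\begin{equation}\label{eq:dominant}
v_i(e_i)<v_i(e_l)\qquad\text{for }1\leq i\leq s,\ 0\leq l\leq s,\ l\neq i.
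\end{equation}
After multiplying by a common denominator from $S$, all $e_i$ lie in $R$, the element $e_0$ is a unit of $L$, and $d_i$ divides $e_i$.

Let $t_n=e_0^n+\dots+e_s^n$.
By~\eqref{eq:dominant} we have $v_i(t_n)=nv_i(e_i)$, so $t_n\notin\fp_i$.
Modulo any other maximal ideal, $t_n\equiv e_0^n$.
Hence $t_n\in S$.
On the element of $Q_{F_k}^\Pi$ that acts as $[t_n]$, the characters $\xi^k$ eventually take the value $nr_0$, where
\[
r_0=\sum_{i=1}^s\sum_{\alpha\in I_i}c_{i\alpha}\,v_i(e_i).
\]
Fix $k$.
We have $\sh([t_n])\leq nr_0$ with respect to $(\Gamma_{F_k},\xi^k)$.
For $t_n\in F_k$ this holds because $[t_n]$ is inner and $\sh(\id)=0$.
For $t_n\notin F_k$, a larger shift would give $\xi^l\in\Sigma^m(\Gamma_{F_l})$ for large $l$ by Proposition~\ref{prop:torus}(1).
Now $[t_n]$ is the composition
\[
\cU(R_{F_k})\xrightarrow{[z_0+\dots+z_s]}N_{F_k}\xrightarrow{[e]^n}N_{F_k}\xrightarrow{z_i\mapsto1}\cU(R_{F_k}),
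\]
in which the outer maps do not depend on $n$.
Therefore $r_k=\rho([e])$ is at most $r_0$, and Proposition~\ref{prop:torus}(2) yields
\begin{equation}\label{eq:bad}
(\xi^k,r_k)\notin\Sigma^m(G_{F_k,e}).
\end{equation}

\emph{Step 3: The action on a join.}
Setting $z_i=1$ and all other variables equal to $0$, and then retracting to $\cU_{I_i}$, we obtain an epimorphism
\[
N_{F_k,e}\to\prod_{i=1}^s\cU_{I_i}(R_{F_k}[1/e_i]).
\]
Through it, $G_{F_k,e}$ acts on the join of the complexes $\Opp_{I_i}(R_{F_k}[1/e_i])$ with a simplex as fundamental domain.
This join is $(m-1)$-connected, by the choice of the $d_i$ and because $\sum_i|I_i|\geq m+1$.

A face of the fundamental domain is given by subsets $J_i\subseteq I_i$, at least one of them proper.
Its stabilizer is the group $G'$ of Lemma~\ref{lem:weak}, where $\Psi$ consists of all pairs except those that satisfy, for some $i\geq1$,
\begin{equation}\label{eq:excluded}
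z^\mu=z_i^{|\beta|},\qquad\supp\beta\subseteq I_i,\qquad\supp\beta\nsubseteq J_i .
\end{equation}
By~\eqref{eq:bad} and Citation~\ref{cit:htp}(4), the character $(\xi^k,r_k)$ lies outside $\Sigma^m$ of one of these stabilizers.
So it decomposes as in Lemma~\ref{lem:weak}.
Along a subsequence, the face and the pairs $(\beta_j,\mu_j)\in\Psi$ do not depend on $k$.
Passing to the limit as in Step 1, we obtain valuations $w_j$ of $L$ with
\begin{equation}\label{eq:limit}
\xi^k=\sum_jw_j\circ\beta_j\ \text{ for all }k,\qquad\sum_jw_j(e^{\mu_j})\leq r_0 .
\end{equation}

Since $S$ generates $L^\times$, we can compare this with~\eqref{eq:xi} by means of Lemma~\ref{lem:indep}.
Each $w_j$ either vanishes on $L^\times$ and is non-negative, or has the form $a_jv_{i(j)}$ with $a_j>0$.
Furthermore,
\begin{equation}\label{eq:roots}
\sum_{j\colon i(j)=i}a_j\beta_j=\sum_{\alpha\in I_i}c_{i\alpha}\alpha\qquad\text{for every }i.
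\end{equation}
By~\eqref{eq:dominant}, the valuations of the second kind satisfy
\[
w_j(e^{\mu_j})\geq a_j|\beta_j|\,v_{i(j)}(e_{i(j)}),
\]
with equality only if $z^{\mu_j}$ is a power of $z_{i(j)}$.
By~\eqref{eq:roots} the right sides add up to $r_0$.
So~\eqref{eq:limit} forces equality for all these $j$.
Also $\supp\beta_j\subseteq I_{i(j)}$ by~\eqref{eq:roots}.
As the pairs~\eqref{eq:excluded} do not occur, it follows that $\supp\beta_j\subseteq J_{i(j)}$.
But then~\eqref{eq:roots} gives $J_i=I_i$ for all $i$, a contradiction.
\end{proof}

\section{The negative direction}\label{sec:neg}

In this section $H=\cU(R)\rtimes Q$, where $Q$ acts through homomorphisms $\alpha\colon Q\to R^\times$, one for each $\alpha\in\Pi$.
We assume that $R\neq0$ is a finitely generated $\Z Q$-module through each $\alpha$.
By Citation~\ref{cit:BS}, the set $\Delta(H)$ of all characters $v\circ\alpha$ is a finite union of rational polyhedral cones.
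We first realize its rational points over non-archimedean local fields, in the spirit of~\cite{BG84}.

\begin{lemma}\label{lem:local-field}
Let $\psi=v\circ\alpha$ be non-zero and rational.
Then there are a local field $K$, a valuation $v'$ defining its topology, and a homomorphism $\varphi\colon R\to K$ with dense image, such that $\psi=v'\circ\varphi\circ\alpha$.
\end{lemma}
\begin{proof}
The subring $R_+$ generated by $\alpha(Q_\psi)$ is finitely generated.
Let $t=\alpha(q)$, where $\psi(q)>0$ generates $\psi(Q)$.
Since $v\geq0$ on $R_+$ and $v(t)>0$, the element $t$ lies in a maximal ideal $\fm$ of $R_+$.
It is not a zero divisor, so we can choose a prime $\fq\subseteq\fm$ that is maximal with $t\notin\fq$.
Then $(R_+/\fq)_\fm$ has dimension one, and hence so has the finitely generated domain $R_+/\fq$.
Its fraction field is a global field.
Complete it at a place above $\fm$.
As $R$ is finite over $R_+[1/t]$, we get a homomorphism $\varphi$ from $R$ to a finite extension of this completion.
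It sends $\alpha(\ker\psi)$ to elements of value zero, and $t$ to an element of positive value.
The closure $K$ of $\varphi(R)$ contains $\Q_p$ or $\mathbb{F}_p(\!(t)\!)$ and is finite over it, so $K$ is a local field.
It remains to scale its valuation.
\end{proof}

\begin{proposition}\label{prop:neg}
Let $\chi=\psi_1+\dots+\psi_k$, where $k\geq1$ and the $\psi_j\in\Delta(H)$ are non-zero and rational.
Suppose that the $\psi_j$ are linearly independent, or that $\chi=0$ and any $k-1$ of them are linearly independent.
Then $\C$ is not of type $FP_k$ over $\C H_\chi$.
\end{proposition}
\begin{proof}
Write $U=\cU(R)$ and $\psi_j=v_j\circ\varphi_j\circ\alpha_j$ with $\varphi_j\colon R\to K_j$ as in Lemma~\ref{lem:local-field}.
Let $\theta_j\colon U\to K_j$ be the $\alpha_j$-coordinate followed by $\varphi_j$.
If the $\psi_j$ with $j\in J$ are linearly independent, then $U$ has dense image in $\prod_{j\in J}K_j$.
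To see this we may assume that the $\alpha_j$ all equal one root $\alpha$.
Given $l\in J$, choose $q\in Q$ with $\psi_l(q)=0$ and $\psi_j(q)>0$ for $j\in J\setminus\{l\}$.
Then $\alpha(q)^{n!}$ converges to the $l$-th primitive idempotent of the product, and density follows.

Fix non-trivial continuous additive characters $\omega_j\colon K_j\to\C^\times$.
Let $r$ run over the positive integers that lie in the value groups of all $v_j$.
Choose $b_{jr}\in K_j$ of value $r$, and put $\omega^r(u)=\prod_j\omega_j(b_{jr}\theta_j(u))$.
For $x\in Q$ we then have
\begin{equation}\label{eq:omega}
\omega^r(xux^{-1})=\prod_j\omega_j(y_j\theta_j(u)),\qquad v_j(y_j)=r+\psi_j(x),
\end{equation}
where $y_j=b_{jr}\varphi_j(\alpha_j(x))$.
Put $\nu_r(x)=\min_j(r+\psi_j(x))$.
We claim:
\begin{itemize}
\item[$(\dagger)$] For every $c$ there is a finite subset of $U$ on which the character~\eqref{eq:omega} is non-trivial whenever $r$ is large and $|\nu_r(x)|\leq c$.
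\end{itemize}
Let the minimum be attained at $l$.
If $\chi=0$, then $\psi_{l'}(x)\geq0$ for some $l'$.
For large $r$ we have $l'\neq l$, and the $l'$-th factor in~\eqref{eq:omega} is trivial on any given finite set, so we can ignore it.
The remaining $\psi_j$ are linearly independent.
By density there is a $u$ with $\omega_l(y_l\theta_l(u))\neq1$ for which the other remaining $\theta_j(u)$ are so small that $\omega_j(y\theta_j(u))=1$ whenever $v_j(y)\geq-c$.
The same $u$ works near $y_l$, and $y_l$ ranges over a compact subset of $K_l^\times$.
This proves $(\dagger)$.
In particular $\omega^r\neq1$ for large $r$, and we only keep such $r$.

Let $M^r$ be the right $\C H$-module induced from $\omega^r$.
It has the basis $Q$, and $U$ acts on the basis element $x$ by~\eqref{eq:omega}.
A nilpotent group has no homology with coefficients in a non-trivial one-dimensional representation.
So $H_\ast(H;M^r)=0$.
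Let $E'\leq E$ be a subspace that $(\psi_1,\dots,\psi_k)$ maps isomorphically onto the vectors in $\R^k$ with sum zero.
Then $\sigma_r=\{x\in E'\mid\nu_r(x)\geq0\}$ is a $(k-1)$-simplex.
We define submodules of $\prod_rM^r$ by asking that, for some $c$ independent of $r$, the support of the $r$-th component lies
\[
\begin{array}{ll}
\text{in }\{\chi\geq-c\}&\text{for }M,\\
\text{in }\{\chi\geq-c,\ \nu_r\leq c\}&\text{for }M_0,\\
\text{within distance }c\text{ of }\sigma_r&\text{for }M_1.
\end{array}
\]
Put $M_2=M_0\cap M_1$.
By~\eqref{eq:omega}, $U$ acts trivially on $M/M_0$, and hence on its submodule $M_1/M_2$.

We have $H_\ast(U;M_2)=0$.
Indeed, consider the part of $M_2$ given by a fixed $c$, on whose supports $|\nu_r|$ is bounded.
A finitely generated subgroup of $U$ acts on it through finitely many characters, because the $y_j\theta_j(u)$ stay in compact subgroups.
By $(\dagger)$ these characters are all non-trivial once the subgroup is large enough.
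The assertion follows by passing to direct limits.
Consequently $H_\ast(H;M_1)\cong H_\ast(H;M_1/M_2)$.

We compute the homology of $Q$ with the standard cubulation of $E$.
Chains with coefficients in $M$ are then sequences of finite cubical chains in $E$.
Cubical approximations of the simplices $\sigma_r$ define a class $\zeta\in H_{k-1}(Q;M_1/M_2)$.
Its image in $H_{k-1}(Q;M/M_0)$ is non-zero.
To see this, take intersection numbers with a generic translate of the subspace $\{\psi_1=\dots=\psi_k\}$, which has codimension $k-1$.
On the points near this subspace with $\chi\geq-c$, the functions $\nu_r$ tend to infinity uniformly.
So for large $r$ the intersection number vanishes on any given chain with coefficients in $M_0$.
It also vanishes on boundaries, but it is $\pm1$ on $\sigma_r$.

As $H\to Q$ splits, $\zeta$ lifts to $H_{k-1}(H;M_1/M_2)\cong H_{k-1}(H;M_1)$.
So its image in $H_{k-1}(Q;M/M_0)$ comes from $H_{k-1}(H;M)$, and $H_{k-1}(H;M)\neq0$.

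On the other hand, $M=(\prod_rM^r_+)\otimes_{\C H_\chi}\C H$, where $M^r_+$ is spanned by $Q_\chi$, and $\C H$ is a flat localization of $\C H_\chi$.
If $\C$ were of type $FP_k$ over $\C H_\chi$, then $\operatorname{Tor}_{k-1}^{\C H_\chi}(-,\C)$ would commute with products~\cite[VIII.4]{Bro82}.
This would give $H_{k-1}(H;M)=\prod_rH_{k-1}(H;M^r)=0$.
\end{proof}

\begin{theorem}\label{thm:neg}
If $H$ is of type $FP_m$ over $\Q$, then $\Delta(H)$ is $m$-tame.
If $H$ is of type $FP_m$, then $\Delta(H)_m$ is disjoint from $\Sigma^m(H;\Z)$.
\end{theorem}
\begin{proof}
Recall that $\Delta(H)$ is a finite union of rational cones.
If it is not $m$-tame, there is therefore a vanishing sum of at most $m$ non-zero rational elements.
In a shortest such sum every proper subfamily is linearly independent, and Proposition~\ref{prop:neg} applies.
By Carath\'eodory's theorem, a non-zero element of $\Delta(H)_m$ is a sum of at most $m$ linearly independent elements of $\Delta(H)$.
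It is thus a limit of such sums with rational terms.
These lie outside the open set $\Sigma^m(H;\Z)$ by Proposition~\ref{prop:neg}.
\end{proof}

\section{$\Sigma$-invariants of Borel groups}\label{sec:final}

The following theorem contains Theorems~\ref{intro:Fm} and~\ref{intro:Sigma}.
Every cone is $1$-tame, so its case $m=1$ describes finite generation.

\begin{theorem}\label{thm:main}
Let $\cB=\cU\rtimes\cT$ be a Borel subgroup of a split reductive group scheme over $\Z$ with simple roots $\Pi\neq\emptyset$.
Let $R\neq0$ be a commutative ring, let $\cU(R)\leq H\leq\cB(R)$, and put $Q=H\cap\cT(R)$.
For every $m\geq1$ the following are equivalent.
\begin{enumerate}
\item $H$ is of type $F_m$.
\item $H$ is of type $FP_m$ over $\Q$.
\item $Q$ is finitely generated, $R$ is a finitely generated $\Z[\alpha(Q)]$-module for each $\alpha\in\Pi$, and $\Delta(H)$ is $m$-tame.
\end{enumerate}
If they hold, then
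\[
\Sigma^m(H)=\Sigma^m(H;\Z)=\operatorname{Hom}(H,\R)\setminus\Delta(H)_m .
\]
\end{theorem}
\begin{proof}
We have $H=\cU(R)\rtimes Q$, and (1) implies (2).
If (2) holds, then $H$ is finitely generated, and so are its quotients $R\rtimes_\alpha Q$.
This gives the first two conditions in (3), which we assume from now on.
Passing to a subgroup of finite index, we may also assume that $Q$ is free abelian.
Then Theorem~\ref{thm:neg} shows that (2) implies (3).

Suppose that (3) holds.
Let $Q_0=Q^\Pi$, and map it to $R^\times$ by $(q_\alpha)\mapsto\prod_\alpha\alpha(q_\alpha)$.
A sum of valuations vanishes on $Q_0$ exactly if it vanishes on each $\alpha(Q)$.
So the cone of the $\Z Q_0$-module $R$ is $m$-tame, and Theorem~\ref{thm:pos} applies to $\Gamma=\cU(R)\rtimes Q_0^\Pi$.
Embed $Q$ in $Q_0^\Pi$ by using, in the component $\alpha$, the inclusion of the $\alpha$-th factor of $Q_0$.
This makes $Q$ a direct factor of $Q_0^\Pi$, and $H$ a subgroup of $\Gamma$ that contains $[\Gamma,\Gamma]$.

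Suppose that a non-zero character $\xi\notin\Sigma^m(\Gamma)$ vanishes on $H$.
By Theorem~\ref{thm:pos} it is a sum of at most $m$ terms $v_j\circ\alpha_j$.
By tameness each $v_j$ vanishes on $\alpha_j(Q)$.
So $v_j$ is non-negative on $R$ and vanishes on $R^\times$.
Hence $\xi=0$, a contradiction.
Now Citation~\ref{cit:htp}(3) gives (1).

Finally, let $\chi\notin\Sigma^m(H)$ be a non-zero character.
It factors through $Q$ by Lemma~\ref{lem:nonvanishing}, and it extends to a character outside $\Sigma^m(\Gamma)$ by Corollary~\ref{cor:extend}.
Theorem~\ref{thm:pos} then shows that $\chi\in\Delta(H)_m$.
Together with Theorem~\ref{thm:neg} we obtain
\[
\operatorname{Hom}(H,\R)\setminus\Delta(H)_m\subseteq\Sigma^m(H)\subseteq\Sigma^m(H;\Z)\subseteq\operatorname{Hom}(H,\R)\setminus\Delta(H)_m .\qedhere
\]
\end{proof}

\end{document}
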